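# Optimal domains and the role of the dimension in oscillation estimates for non-Newtonian fluids with perfect slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the stationary generalized Stokes system with Orlicz growth and perfect slip boundary conditions. We determine the optimal modulus of boundary regularity under which stress and pressure inherit the mean oscillation of the data. It enters through a Zygmund condition on the normal. For BMO estimates this condition is strictly weaker than $C^{1,1}$ if the fluid is Newtonian or shear thinning, whereas for shear thickening power laws even $C^2$ is insufficient. The estimates hold in the plane and, for nearly Newtonian laws, in every dimension. They do not hold for all laws in all dimensions: for $n\ge4$ we construct a smooth, uniformly elliptic law and a Lipschitz solution of the homogeneous system which is not $C^1$.

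## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded $C^1$ domain with outer normal $\nu$. This paper concerns the system

$$-\operatorname{div}\mathcal S(Du)+\nabla\pi=-\operatorname{div}F,\qquad \operatorname{div}u=0\qquad\text{in }\Omega,\tag{1.1}$$

$$u\cdot\nu=0,\qquad [(\mathcal S(Du)-F)\nu]_{\tan}=0\qquad\text{on }\partial\Omega.\tag{1.2}$$

Here $Du$ is the symmetric gradient, $F$ is symmetric, $[\,\cdot\,]_{\tan}$ is the tangential part, and $\mathcal S(A)=\Phi'(|A|)A/|A|$ for a convex potential $\Phi$. The model is the power law $\mathcal S(A)=|A|^{p-2}A$.

For $n=2$, Mácha and Schwarzacher [MS] proved global estimates in BMO and in its weighted versions. For shear thinning fluids they bound $\mathcal S(Du)$ and $\pi$ in BMO on $C^{1,1}$ domains. For shear thickening fluids they bound $\nabla u$ instead of the stress, and they bound the pressure only under a Dini condition. We ask on which domains, and in which dimensions, the full estimate is true.

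For $\varsigma:(0,1]\to(0,\infty)$ we write $\partial\Omega\in Z^\varsigma$ if $\partial\Omega$ is covered by finitely many Cartesian charts in which $\Omega=\{x_n>h(x')\}$, with $h\in C^1$ and

$$|\nabla h(x'+y')-2\nabla h(x')+\nabla h(x'-y')|\le C\,|y'|\,\varsigma(|y'|).\tag{1.3}$$

The class $Z^\varsigma$ contains $C^{2,\varsigma}$. The class $Z^1$ contains $C^{1,1}$, and also boundaries whose normal is nowhere differentiable. For power laws our results give the following two corollaries. The space $\overline{\mathrm{BMO}}$ of [MS] is recalled in Subsection 1.1.

**Corollary 1.1.** *Let $\mathcal S(A)=|A|^{p-2}A$, where either $n=2$ and $1<p<\infty$, or $n\ge3$ and $|p-2|\le\varepsilon(n)$. Put*

$$\sigma(r)=1\quad\text{if }p\le2,\qquad \sigma(r)=\big(\log(e/r)\big)^{-\frac{p-2}{p-1}}\quad\text{if }p>2 .$$

*If $\partial\Omega\in Z^\sigma$, then weak solutions of (1.1)–(1.2) satisfy*

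$$\|\mathcal S(Du)\|_{\overline{\mathrm{BMO}}}+\|\pi\|_{\mathrm{BMO}}\le C\|F\|_{\overline{\mathrm{BMO}}}.$$

*The modulus $\sigma$ is optimal in the sense of Theorem 1.9. In particular, for $p>2$ the estimate fails on some $C^2$ domain.*

**Corollary 1.2.** *Let $n\ge2$, $0<\beta<1$, $|p-2|\le\varepsilon(n,\beta)$ and $\mathcal S(A)=|A|^{p-2}A$. Let $\partial\Omega\in C^{2,\alpha}$ with $\alpha=\beta/\min\{1,p-1\}$. If $F\in C^\beta(\overline\Omega)$ and $[F\nu]_{\tan}=0$, then $\mathcal S(Du)$ and $\pi$ belong to $C^\beta(\overline\Omega)$.*

One would like to have such results for every admissible $\Phi$ in every dimension. This is false.

**Theorem 1.3.** *There is $\Phi\in C^\infty[0,\infty)$, with $\Phi''>0$ everywhere and $\Phi'(t)=t$ for all small and all large $t$, such that the following holds for every $n\ge4$.*

*(a) System (1.1) with $F=0$ has a weak solution in $\mathbb R^n$ whose velocity is Lipschitz, positively one-homogeneous and not linear.*

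*(b) On a ball $\Omega$ there is $F\in\bigcap_{\beta<1}C^\beta(\overline\Omega)$ with $F\nu=0$ for which (1.1)–(1.2) has a weak solution with $\mathcal S(Du)\notin\mathrm{VMO}$.*

We now describe the earlier work. BMO estimates for the $p$-Laplace system go back to [DM] and [DKS1]. Sharp boundary conditions for its Dirichlet problem were found in [BCDS]. For the linear Stokes system with slip, $L^s$ estimates hold on $C^{1,1}$ domains [AACG]. Breit and Schwarzacher [BS] obtained fractional Sobolev estimates for it under multiplier conditions on the boundary. In [MS] and [BS] the class $C^{1,1}$ is regarded as the limit for BMO estimates. Corollary 1.1 shows that the limit is the larger class $Z^1$, already for $p=2$.

The interior theory behind [MS] is due to Diening, Kaplický and Schwarzacher [DKS2]. They leave open whether solutions of the homogeneous system have Hölder continuous gradients when $n\ge3$, and the question is again recorded as open in [CGPS]. For systems without pressure that depend on the modulus of the full gradient, the answer is positive by Uhlenbeck's theorem [U] and its Orlicz version [DSV]. Theorem 1.3 gives a negative answer for (1.1) when $n\ge4$. Singular minimizers of general convex integrands are classical [N, SY, MoS], but those integrands are not functions of $|Du|$.

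### 1.1. Main assumptions

We write $\langle f\rangle_U$ for the mean of $f$ over $U$.

**Assumption 1.4 (Stress tensor).** $\Phi\in C^1[0,\infty)\cap C^2(0,\infty)$ is an N-function, and for some $1<p_1\le2\le p_2<\infty$,

$$p_1-1\le t\Phi''(t)/\Phi'(t)\le p_2-1\qquad(t>0).\tag{1.4}$$

A *weak solution* of (1.1)–(1.2) is a pair $(u,\pi)\in W^{1,\Phi}\times L^{\Phi^*}$ with $\operatorname{div}u=0$ and $u\cdot\nu=0$, such that $\int_\Omega(\mathcal S(Du)-F-\pi I):\nabla\varphi=0$ for all $\varphi\in W^{1,\Phi}$ with $\varphi\cdot\nu=0$.

Put $\Psi=(\Phi')^{-1}$ and $V(A)=\sqrt{\Phi'(|A|)/|A|}\,A$. The shifted N-functions are given by $\Phi_a'(t)=\Phi'(a+t)\,t/(a+t)$. For a symmetric matrix $P$ and $\lambda>0$, define $\kappa=\kappa(P,\lambda)$ by $\Phi'_{|P|}(\kappa)=\lambda$. Thus $\kappa$ is the change of strain that produces a change $\lambda$ of stress near $P$. We say that $(P,\lambda)$ *controls* a matrix field $E$ on $U$ if

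$$\big\langle|V(E)-V(P)|^2\big\rangle_U\le\kappa\lambda .$$

**Assumption 1.5 (Interior estimate).** There are $\gamma\in(0,1]$ and $c_\gamma$ with the following property. If $v$ solves (1.1) with $F=0$ in a cube $Q$, and $(P,\lambda)$ controls $Dv$ on $Q$ with $\operatorname{tr}P=0$, then

$$\operatorname{osc}_{\theta Q}\mathcal S(Dv)\le c_\gamma\theta^\gamma\lambda\qquad(0<\theta\le\tfrac12).$$

**Assumption 1.6 (Weight).** The function $\omega:(0,\infty)\to(0,1]$ is nondecreasing and equals $1$ on $[1,\infty)$. Moreover, $\omega(r)r^{-\beta}$ is nonincreasing for some $\beta\in[0,\gamma)$.

A weight for which $\omega(r)r^{-\beta}$ is only almost decreasing, as in [MS], is equivalent to one of this kind. With $\Omega_{x,r}=\Omega\cap B_r(x)$ we set

$$\|f\|_{\mathrm{BMO}_\omega}=\sup_{x\in\overline\Omega,\,r>0}\frac{\langle|f-\langle f\rangle_{\Omega_{x,r}}|\rangle_{\Omega_{x,r}}}{\omega(r)},\qquad
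\|F\|_{\overline{\mathrm{BMO}}_\omega}=\|F\|_{\mathrm{BMO}_\omega}+\sup_{x\in\partial\Omega,\,r>0}\frac{\langle|[F\nu(x)]_{\tan}|\rangle_{\Omega_{x,r}}}{\omega(r)} .$$

The tangential part is taken at $x$. The relevant boundary modulus is

$$\sigma(r)=\omega(r)\,\inf\Big\{\frac{\Psi(mb)}{b\,\Psi(m)}:\ m>0,\ \omega(r)\le b\le W(r)\Big\},\qquad W(r)=1+\int_r^1\omega(t)\frac{dt}t .\tag{1.5}$$

It is nondecreasing, and $\sigma\le\omega$. For the power law,

$$\sigma=\omega^{\frac1{p-1}}\quad(p\le2),\qquad \sigma=\omega\,W^{-\frac{p-2}{p-1}}\quad(p\ge2).\tag{1.6}$$

### 1.2. Main results

**Theorem 1.7 (Global estimates).** *Let $n\ge2$, let Assumptions 1.4–1.6 hold, and let $(u,\pi)$ be a weak solution of (1.1)–(1.2).*

*(a) If $\partial\Omega\in Z^\sigma$, then*

$$\|\mathcal S(Du)\|_{\overline{\mathrm{BMO}}_\omega}+\|\pi\|_{\mathrm{BMO}_\omega}\le C\|F\|_{\overline{\mathrm{BMO}}_\omega}.$$

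*(b) If $\Phi''$ is almost increasing and $\partial\Omega\in Z^\varsigma$ with $\varsigma=\omega^{1/(p_2-1)}$, then*

$$\|Du\|_{\overline{\mathrm{BMO}}_\varsigma}+\|\nabla u\|_{\mathrm{BMO}_\varsigma}\le C\,\Psi\big(\|F\|_{\overline{\mathrm{BMO}}_\omega}\big).$$

*The constant $C$ depends only on $\Omega$ and on the constants in the assumptions.*

In the plane, Assumption 1.5 is no additional restriction in the setting of [MS]. Indeed, let $n=2$ and let $\Phi''$ be almost monotone. By [DKS2, Theorem 1.1] there is $\beta_0>0$, the exponent used in [MS], such that for $0<\gamma<\beta_0$ solutions with $F=0$ satisfy

$$[\mathcal S(Dv)]_{C^\gamma(B_R)}\le cR^{-\gamma}\big\langle|\mathcal S(Dv)-\langle\mathcal S(Dv)\rangle_{B_{2R}}|\big\rangle_{B_{2R}}.$$

By (2.4) and (2.5) below, this gives Assumption 1.5. In arbitrary dimension we prove the following.

**Theorem 1.8 (Nearly Newtonian laws).** *For $n\ge2$ and $0<\gamma<1$ there is $\varepsilon>0$ such that Assumption 1.4 with $p_2-p_1\le\varepsilon$ implies Assumption 1.5 with exponent $\gamma$.*

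**Theorem 1.9 (Optimality).** *Let Assumptions 1.4–1.6 hold. Let $\varsigma(r)/r$ be nonincreasing, let $r\varsigma(r)$ be nondecreasing, and suppose that $\limsup_{r\to0}\varsigma(r)/\sigma(r)=\infty$. Then there is a bounded domain with $\partial\Omega\in Z^\varsigma$ on which*

$$\|\mathcal S(Du)\|_{\mathrm{BMO}_\omega}\le C\|F\|_{\overline{\mathrm{BMO}}_\omega}\tag{1.7}$$

*holds for no constant $C$ independent of $F$. If $\sigma(r)\to0$ as $r\to0$, the domain can also be taken of class $C^2$.*

Corollaries 1.1 and 1.2 follow from these theorems, (1.6) and Campanato's characterization of Hölder spaces.

**Remark 1.10.** We do not decide whether Assumption 1.5 holds for every $\Phi$ when $n=3$, or for power laws far from $p=2$ when $n\ge3$. We also do not determine the best $\gamma$ in the plane. By Theorem 1.7, any interior result on these questions extends to the boundary.

### 1.3. Technical novelties

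From [MS] we take the reflection across a flat boundary and the idea of compensating curvature by a shear. The comparison method is that of [DM, DKS1, DKS2], and the boundary is extended by mollification, as in [BS].

We make two changes. First, the shear is adapted to the curvature averaged at the current scale, so that no pointwise curvature is needed. Second, we iterate the property of being controlled by $(P,\lambda)$. This avoids reverse Hölder inequalities and treats shear thinning and shear thickening together.

For Theorem 1.3 we find a homogeneous solution first and the potential afterwards, as in [N, SY, MoS]. The difficulty specific to our problem is that $|Du|$ and $|\mathcal S(Du)|$ must increase together. Section 6, which contains this construction, can be read independently.

## 2. Preliminaries

We write $Q_r$ for the cube of side $r$ centered at the origin, and $Q_r^+=Q_r\cap\{x_n>0\}$. The *base* of $Q_r^+$ is its face in $\{x_n=0\}$. Let $\mathcal P$ be the space of symmetric matrices with $P_{in}=0$ for $i<n$.

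A *test field* on $Q_r^+$ is a solenoidal $\varphi\in W^{1,\Phi}$ with $\varphi_n=0$ on the base and $\varphi=0$ on the other faces. Such a field satisfies $\int P:\nabla\varphi=0$ for every $P\in\mathcal P$.

### 2.1. Orlicz functions

Each $\Phi_a$ satisfies (1.4), because $t\Phi_a''/\Phi_a'$ is a convex combination of $1$ and the corresponding quotient for $\Phi$ at $a+t$. By [DE] (see also [DKS2, Section 2]),

$$\begin{gathered}(\mathcal S(A)-\mathcal S(B)):(A-B)\sim|V(A)-V(B)|^2\sim\Phi_{|A|}(|A-B|),\\ |\mathcal S(A)-\mathcal S(B)|\sim\Phi'_{|A|}(|A-B|).\end{gathered}\tag{2.1}$$

Since $\Phi'(a+t)\sim\Phi'(a)+\Phi_a'(t)$, the number $\kappa=\kappa(P,\lambda)$ satisfies

$$|P|+\kappa\sim\Psi(b),\qquad\kappa\sim\lambda\Psi(b)/b,\qquad\text{where }b=|\mathcal S(P)|+\lambda.\tag{2.2}$$

The conditions $|\mathcal S(P')-\mathcal S(P)|\le c\lambda$ and $|P'-P|\le c\kappa$ are equivalent, up to the value of $c$. They imply $\kappa(P',\lambda)\sim\kappa$, and hence

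$$s\lambda\,\kappa(P',s\lambda)\ge c^{-1}s^{p_1'}\kappa\lambda\qquad(0<s\le1).\tag{2.3}$$

To $(P,\lambda)$ we associate $\phi(t)=\Phi_{|P|}(\kappa t)/(\kappa\lambda)$. It satisfies (1.4) and $\phi'(1)=1$. All Lebesgue and Luxemburg norms are taken with normalized measure, so

$$\|f\|_{L^{p_1}}\le c\|f\|_\phi\le c\|f\|_{L^{p_2}},\qquad\|f\|_{L^1}\le c\|f\|_{\phi^*}\le c\|f\|_{L^{p_1'}}.\tag{2.4}$$

If $(P,\lambda)$ controls $E$, then (2.1) gives

$$\|E-P\|_\phi\le c\kappa,\qquad\|\mathcal S(E)-\mathcal S(P)\|_{\phi^*}\le c\lambda.\tag{2.5}$$

Conversely, the first inequality implies that $(P,c'\lambda)$ controls $E$.

### 2.2. Korn and Poincaré inequalities

The following facts hold on a bounded John domain $U$, with constants depending only on $n$, $p_1$, $p_2$ and the John constant [DRS, Section 6]:

$$\|\nabla v-\langle\nabla v\rangle\|_\phi\le c\|Dv-\langle Dv\rangle\|_\phi,\qquad\|v-\langle v\rangle\|_\phi\le c\operatorname{diam}(U)\|\nabla v\|_\phi .$$

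Moreover, every $f$ with mean zero is the divergence of a Bogovskii field $v\in W_0^{1,\phi}(U)$ with $\|\nabla v\|_\phi\le c\|f\|_\phi$. By duality, if $\operatorname{div}\Sigma=\nabla\pi$ in $U$ and $\Sigma_0$ is constant, then

$$\|\pi-\langle\pi\rangle\|_{\phi^*}\le c\|\Sigma-\Sigma_0\|_{\phi^*}.\tag{2.6}$$

### 2.3. A lower bound for the modulus

**Lemma 2.1.** *Under Assumptions 1.4–1.6 we have $\Phi_a'(st)\le cs^\gamma\Phi_a'(t)$ for $a,t\ge0$ and $0<s\le1$. Moreover, there is $\eta\in(0,1/(2p_2))$ with $\sigma(r)\ge c^{-1}r^{1-3\eta}$.*

*Proof.* The field $v=t\,(x_1x_2,-\frac12(x_1^2+x_2^2),0,\dots,0)$ has $Dv=tx_2\operatorname{diag}(1,-1,0,\dots,0)$. It solves the homogeneous system with a pressure depending only on $x_2$, and $(0,\Phi'(t))$ controls $Dv$ on $Q_1$. Assumption 1.5 gives the first claim for $a=0$. For general $a$ put $\varrho=(a+st)/(a+t)\ge s$. Then $\Phi_a'(st)/\Phi_a'(t)\le cs\varrho^{\gamma-1}\le cs^\gamma$.

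It follows that $\Psi(mb)\ge c^{-1}\min\{1,b^{1/\gamma}\}\Psi(m)$. Therefore

$$c\,\sigma(r)\ge\min\{\omega(r)^{1/\gamma},\omega(r)/W(r)\}\ge r^{\beta/\gamma}/\log(e/r),$$

and $\beta/\gamma<1$. ∎

We fix this $\eta$.

## 3. Flattening and transformation

In this section $\varsigma$ is bounded and nondecreasing, and $\partial\Omega\in Z^\varsigma$. We fix $x_0\in\partial\Omega$ and use Cartesian coordinates with $x_0=0$ and $\nu(x_0)=-e_n$. Constants do not depend on $x_0$.

**Lemma 3.1.** *There are $r_\Omega>0$ and a volume preserving $C^1$ diffeomorphism $T$ on $Q_{r_\Omega}$, with $T(0)=0$ and with $T(x)\in\Omega$ exactly when $x_n>0$. There is also a matrix field $G$, continuous on $\overline{Q^+_{r_\Omega}}$ and smooth inside, with the following properties.*

*(a) $G^2=0$, and for $x$ in the base, $I+G(x)$ maps $e_n^\perp$ onto the tangent space of $\partial\Omega$ at $T(x)$.*

*(b) For $r\le r_\Omega$ there is a constant tensor $K_r$ such that, on $Q_r^+$,*

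$$|\nabla T-I|+|G|+r|K_r|\le cr^{1-\eta},\qquad|\nabla G-K_r|\le c\,\varsigma(r)(r/x_n)^\eta.$$

*Proof.* Use chart coordinates $y$ centered at $x_0$, with last basis vector $\mathbf e$. Put $a=\nabla h(0)$ and $t=y_n-a\cdot y'$, so that $t\sim x_n$. With an even mollifier $\chi_t$ define

$$T(y)=y+(h(y')-a\cdot y')\mathbf e,\qquad g=(\chi_t*\nabla h)(y')-a,\qquad Gv=(g\cdot v')\mathbf e .$$

Then $G^2=0$, and $I+G=\nabla T$ on $\{t=0\}$. This proves (a).

By (1.3) and Whitney's approximation inequality, on each ball of radius comparable to $\varrho$ the map $\nabla h$ is within $c\varrho\varsigma(\varrho)$ of an affine map. The mollifier reproduces affine maps, so $|\nabla^2G|\le c\varsigma(x_n)/x_n$. Put $K_r=\nabla G(re_n/2)$. Integration gives

$$|\nabla G-K_r|\le c\varsigma(r)\log(r/x_n),\qquad|\nabla G|\le c\log(1/x_n).$$

Since $G(0)=0$, a further integration gives $|G|\le cr\log(1/r)$ on $Q_r^+$. The same bound holds for $\nabla T-I$, which does not depend on $t$. ∎

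We will use the inequality

$$\|(r/x_n)^\eta f\|_\phi\le c\|f\|_\phi+cr\|\nabla f\|_\phi\qquad\text{on }Q_r^+.\tag{3.1}$$

To prove it, bound $|f|$ on each vertical segment by the mean of $|f|+r|\partial_nf|$ over that segment. Then use $\phi((r/x_n)^\eta t)\le(r/x_n)^{\eta p_2}\phi(t)$, the bound $\eta p_2<1$, and Jensen's inequality.

For a weak solution put $\bar u=u\circ T$, $\bar\pi=\pi\circ T$, $\bar F=F\circ T$ and $E=(Du)\circ T$.

**Lemma 3.2.** *Let $r$ be sufficiently small, let $P\in\mathcal P$, and let $(P,\lambda)$ control $E$ on $Q_r^+$. Take all means and norms over $Q_r^+$, and put $U=|\langle\bar u\rangle|$ and $A=|\langle\nabla\bar u\rangle|$. Then:*

*(a) $\|\nabla\bar u-\langle\nabla\bar u\rangle\|_\phi\le c\kappa+cr^{1-\eta}A$.*

*(b) There is $w\in W^{1,\Phi}(Q_r^+)$ with $w_n=0$ on the base and*

$$\|Dw-E\|_\phi\le c\,\varsigma(r)U+cr^{1-\eta}(A+\kappa).$$

*(c) For every $F_0\in\mathcal P$ and every test field $\varphi$,*

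$$\big|\langle(\mathcal S(E)-\mathcal S(P)):D\varphi\rangle\big|\le c\Big(\|\bar F-F_0\|_{\phi^*}+r^{1-\eta}\big(|F_0|+|\mathcal S(P)|+\lambda\big)\Big)\|\nabla\varphi\|_\phi .$$

*Proof.* (a) We have $|D\bar u-E|\le cr^{1-\eta}|\nabla\bar u|$. Apply Korn's inequality and (2.5), and absorb the small term.

(b) Put $u_0=\langle\bar u\rangle$. The field $\tilde w=(I-G)\bar u=(I+G)^{-1}\bar u$ satisfies $\tilde w_n=0$ on the base, and

$$\nabla\tilde w=\nabla\bar u-G\nabla\bar u-(\nabla G)(\bar u-u_0)-(\nabla G-K_r)u_0-K_ru_0 .$$

By (a), (3.1) and Poincaré's inequality, the second and third terms have norm at most $cr^{1-\eta}(A+\kappa)$. The fourth has norm at most $c\varsigma(r)U$. Every symmetric matrix is the symmetric gradient of a linear field $z$ with $z_n=0$ on the base. Choose such a $z$ for the symmetric part of $K_ru_0$, and put $w=\tilde w+z$.

(c) Define $\psi$ by $\psi\circ T=(I+G)\varphi$ and extend it by zero. It is tangent to $\partial\Omega$, so $\int_\Omega\operatorname{div}\psi=0$. By (3.1),

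$$(\nabla\psi)\circ T=\nabla\varphi+R,\qquad\|R\|_\phi\le cr^{1-\eta}\|\nabla\varphi\|_\phi .$$

Put $\Sigma=\mathcal S(E)-\bar F-(\bar\pi-\langle\bar\pi\rangle)I$. The weak formulation gives

$$\langle(\mathcal S(E)-\mathcal S(P)):D\varphi\rangle=\langle(\bar F-F_0):D\varphi\rangle-\langle\Sigma:R\rangle .$$

Estimate $\|\Sigma\|_{\phi^*}$ by (2.5), and by (2.6) on $T(Q_r^+)$. ∎

## 4. Comparison

**Lemma 4.1.** *Let Assumptions 1.4 and 1.5 hold, and let $0<\beta'<\gamma$. There is $c_1$, and for every sufficiently small $\theta$ there is $\varepsilon>0$, with the following property.*

*Let $E$ be symmetric and trace free, let $P\in\mathcal P$ be trace free, and let $(P,\lambda)$ control $E$ on $Q^+$. Suppose that*

$$\|Dw-E\|_\phi\le\varepsilon\kappa,\qquad\big|\langle(\mathcal S(E)-\mathcal S(P)):D\varphi\rangle_{Q^+}\big|\le\varepsilon\lambda\|\nabla\varphi\|_\phi\tag{4.1}$$

*for some $w$ with $w_n=0$ on the base and for all test fields $\varphi$. Then there is a trace free $P'\in\mathcal P$ such that $|\mathcal S(P')-\mathcal S(P)|\le c_1\lambda$ and $(P',\theta^{\beta'}\lambda)$ controls $E$ on $\theta Q^+$.*

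*The same holds on a full cube, with $\mathcal P$ replaced by all symmetric matrices, no boundary condition on $w$, and solenoidal $\varphi\in W_0^{1,\Phi}$.*

*Proof.* We treat the half cube; for a full cube one omits the reflection. Subtract $\langle\operatorname{div}w\rangle x_ne_n$ and a Bogovskii field from $w$. We may then assume that $\operatorname{div}w=0$ and $\|Dw-E\|_\phi\le c\varepsilon\kappa$.

Extend $w_1,\dots,w_{n-1}$ evenly and $w_n$ oddly to $Q$. Let $v$ solve the homogeneous system in $Q$ with boundary values $w$. By uniqueness $v$ has the same symmetry. Hence $\varphi=w-v$ is a test field, and

$$\langle(\mathcal S(Dv)-\mathcal S(P)):D\varphi\rangle_{Q^+}=0.$$

By (2.1) and Young's inequality, $\|Dv-P\|_\phi\le c\kappa$. Thus $(P,c\lambda)$ controls $Dv$ on $Q$, and Korn's inequality gives $\|\nabla\varphi\|_\phi\le c\kappa$. Now (4.1) and (2.5) yield

$$\langle|V(E)-V(Dv)|^2\rangle_{Q^+}\le c\big\langle(\mathcal S(E)-\mathcal S(Dv)):(D\varphi+E-Dw)\big\rangle_{Q^+}\le c\varepsilon\kappa\lambda .$$

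Put $P'=Dv(0)$, which lies in $\mathcal P$ by symmetry. Put $\lambda'=\theta^{\beta'}\lambda$ and $\kappa'=\kappa(P',\lambda')$. Assumption 1.5 and (2.5) give $|\mathcal S(P')-\mathcal S(P)|\le c_1\lambda$. On $\theta Q$ we have $|\mathcal S(Dv)-\mathcal S(P')|\le c\theta^{\gamma-\beta'}\lambda'$, and therefore $|Dv-P'|\le c\kappa'$. With (2.1) and (2.3) we obtain

$$\langle|V(E)-V(P')|^2\rangle_{\theta Q^+}\le c\big(\theta^{\gamma-\beta'}+\varepsilon\theta^{-n-\beta'p_1'}\big)\kappa'\lambda'.$$

Choose first $\theta$ and then $\varepsilon$ small. ∎

*Proof of Theorem 1.8.* It suffices to find $\theta$, $c_1$ and $\varepsilon$ for which the following step is valid. If $(P,\lambda)$ controls $Dv$ on $Q$, with $v$ and $P$ as in Assumption 1.5, then $(P',\theta^\gamma\lambda)$ controls $Dv$ on $\theta Q$ for some trace free $P'$ with $|P'-P|\le c_1\kappa$. Indeed, one iterates this step around each point of $\frac12Q$ and applies (2.5) and Campanato's theorem.

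The constants $\theta$ and $c_1$ will be determined below. Suppose that the step fails on $Q=Q_1$ for a sequence $\Phi_k,v_k,P_k,\lambda_k$ whose indices $p_{1,k},p_{2,k}$ tend to $2$. In this proof $c$ depends only on $n$. After rescaling, $|P_k|+\kappa_k=1$ and $\Phi_k'(1)=1$, so that $\lambda_k=\kappa_k$. Then $\mathcal S_k$ tends to the identity locally uniformly, and in $C^1_{\rm loc}$ away from $0$.

Along a subsequence, either $\kappa_k$ has a positive limit or $|P_k|\to1$. In both cases

$$\mathcal A_k(X):=\frac{\mathcal S_k(P_k+\kappa_kX)-\mathcal S_k(P_k)}{\lambda_k}\longrightarrow X$$

locally uniformly. Moreover, $|\mathcal A_k(X)|\le c(1+|X|)^{p_{2,k}-1}$.

After subtraction of a rigid motion, $w_k=(v_k-P_kx)/\kappa_k$ is bounded by $c$ in $W^{1,\phi_k}$. It is solenoidal and solves $\operatorname{div}\mathcal A_k(Dw_k)=\nabla\pi_k$, with $\|\pi_k\|_{\phi_k^*}\le c$. A subsequence converges to some $w$, weakly in $W^{1,s}$ for every $s<2$ and strongly in $L^{s_0}$ for some $s_0>2$. The growth bound gives $\mathcal A_k(Dw_k)-Dw_k\to0$ in $L^1$. So $w$ solves the Stokes system, and $\|w\|_{C^2(Q_{3/4})}\le c$.

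Let $\chi\ge0$ be a cutoff supported in $Q_{3/4}$ and equal to $1$ on $Q_{1/2}$. Testing with $\chi(w_k-w)$ gives

$$\begin{aligned}\int\chi\,(\mathcal A_k(Dw_k)-\mathcal A_k(Dw)):D(w_k-w)={}&-\int(\mathcal A_k(Dw_k)-\pi_kI):\big((w_k-w)\otimes\nabla\chi\big)\\&-\int\chi\,\mathcal A_k(Dw):D(w_k-w).\end{aligned}$$

Both terms on the right tend to $0$. Put $P_k'=P_k+\kappa_kDw(0)$; this determines $c_1$. By (2.1),

$$\langle|V_k(Dv_k)-V_k(P_k')|^2\rangle_{\theta Q}\le(c\theta^2+o(1))\,\kappa_k\lambda_k .$$

By (2.3), the step succeeds as soon as $c\theta^2+o(1)\le c^{-1}\theta^{\gamma p_{1,k}'}$. Since $\gamma p'_{1,k}\to2\gamma<2$, this holds for large $k$ if $\theta=\theta(n,\gamma)$ was chosen small. This is a contradiction. ∎

## 5. Oscillation estimates

### 5.1. Proof of Theorem 1.7

We prove both parts together, writing $\varsigma=\sigma$ in case (a). By Lemma 2.1, in both cases $\min\{\omega,\varsigma\}\ge c^{-1}r^{1-3\eta}$.

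**Normalization.** Let $m=\|F\|_{\overline{\mathrm{BMO}}_\omega}$. Every unit vector is a normal of $\partial\Omega$, so the eigenvalues of $\langle F\rangle_\Omega$ differ by at most $cm$. Subtracting a multiple of $I$ from $F$, we may assume $\|F\|_{L^1}\le cm$. The case $m=0$ is then trivial.

Replace $u$, $\pi$, $F$ and $\Phi'(t)$ by $u/\Psi(m)$, $\pi/m$, $F/m$ and $\Phi'(\Psi(m)t)/m$. This preserves the assumptions and $\sigma$, and achieves $m=1=\Phi'(1)$.

The John–Nirenberg inequality and the test function $u$ give $\int_\Omega\Phi(|Du|)\le c$. After subtracting a rigid motion tangent to $\partial\Omega$, Korn's inequality gives $\|u\|_{W^{1,p_1}}\le c$. On each half cube of Section 3, the John–Nirenberg inequality, (2.4) and a telescoping sum provide $F_0\in\mathcal P$ with

$$\|\bar F-F_0\|_{\phi^*}\le c\,\omega(r),\qquad|F_0|\le cW(r).\tag{5.1}$$

**Boundary points.** Fix $\beta'\in(\beta,\gamma)$ and a small $\theta$, and let $\varepsilon$ be given by Lemma 4.1. We will choose $r_0$ small and then $M$ large. Put $r_k=\theta^kr_0$.

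We construct trace free matrices $P_k\in\mathcal P$ such that $(P_k,\lambda_k)$ controls $E$ on $Q^+_{r_k}$ and $|\mathcal S(P_k)-\mathcal S(P_{k-1})|\le c_1\lambda_{k-1}$. The numbers $\lambda_k$ and $\kappa_k=\kappa(P_k,\lambda_k)$ are determined by

$$\lambda_k=M\omega(r_k)\ \text{ in case (a)},\qquad\kappa_k=\Psi(M)\varsigma(r_k)\ \text{ in case (b)}.$$

For $M\ge M(r_0)$ the energy bound allows $P_0=0$.

Suppose that $P_0,\dots,P_k$ have been found. The constants below do not depend on $k$, $r_0$ or $M$. Summing the increments gives, for $j\le k$,

$$|\mathcal S(P_j)|+\lambda_j\le cMW(r_j)\ \text{ in case (a)},\qquad|P_j|+\kappa_j\le c\Psi(M)\log(e/r_j)\ \text{ in case (b)}.$$

By (2.2), in both cases

$$|\mathcal S(P_j)|+\lambda_j\le cMr_j^{-\eta},\qquad\kappa_j\le c\Psi(M)r_j^{-\eta}.\tag{5.2}$$

We also have

$$\lambda_k\ge c^{-1}M\omega(r_k),\qquad\kappa_k\ge c^{-1}\Psi(M)\varsigma(r_k).\tag{5.3}$$

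In case (a) this follows from (2.2) and the definition (1.5), since $(|\mathcal S(P_k)|+\lambda_k)/M$ lies in $[\omega(r_k),cW(r_k)]$. In case (b) it follows from $\Phi_a'\ge c^{-1}\Phi'$ and $\Phi'(\Psi(M)\varsigma)\ge M\varsigma^{p_2-1}$.

Let $A_j$ and $U_j$ be the quantities of Lemma 3.2 at radius $r_j$. Part (a) of that lemma and Poincaré's inequality give

$$A_{j+1}\le(1+cr_j^{1-\eta})A_j+c\kappa_j,\qquad U_{j+1}\le U_j+cr_j(A_j+\kappa_j).$$

For $M\ge M(r_0)$ we have $A_0+U_0\le r_0\Psi(M)$. Hence (5.2) implies

$$A_k\le c\Psi(M)r_k^{-\eta},\qquad U_k\le c\Psi(M)r_0^{1-\eta}.$$

By (5.1)–(5.3), the errors in Lemma 3.2(b) and (c) are at most

$$c\Psi(M)\big(r_0^{1-\eta}\varsigma(r_k)+r_k^{1-2\eta}\big)\le cr_0^\eta\kappa_k,\qquad c\,\omega(r_k)+cMr_k^{1-2\eta}\le c(M^{-1}+r_0^\eta)\lambda_k .$$

Thus (4.1) holds if $r_0$ is small and $M$ is large, and Lemma 4.1 provides $P_{k+1}$.

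It remains to check that $\lambda_{k+1}\ge\theta^{\beta'}\lambda_k$. This is clear in case (a). In case (b),

$$\lambda_{k+1}\ge(\kappa_{k+1}/\kappa_k)^{p_2-1}\Phi'_{|P_{k+1}|}(\kappa_k)\ge c^{-1}\theta^\beta\lambda_k,$$

with $c$ independent of $\theta$. This suffices for small $\theta$, and the induction is complete.

**Interior points.** Let $x\in\Omega$ have distance $d\le r_0/4$ from the boundary. Take a nearest boundary point $x_0$, and choose $k$ with $r_{k+1}<4d\le r_k$. The cube of side $d/\sqrt n$ around $x$ lies in $T(Q^+_{r_k})$ and has comparable measure. So $(P_k,c\lambda_k)$ controls $Du$ on it. If $d>r_0/4$, we start instead from $P=0$ on the cube of side $r_0/(4\sqrt n)$.

After enlarging $M$ by a fixed factor, we repeat the induction on concentric full cubes with $w=u$. Now (4.1) only requires $c\,\omega(r)\le\varepsilon\lambda$, which is ensured by the first bound in (5.3).

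**Conclusion.** For small $r$, each $\Omega_{x,r}$ lies in one of the sets just considered, of comparable diameter. On these sets (2.5), (2.6) and Korn's inequality bound the mean oscillations of $\mathcal S(Du)$ and $\pi$ by $c\lambda$, and that of $\nabla u$ by $c\kappa$. The boundary parts of the seminorms are bounded in the same way, since $[P_k\nu(x_0)]_{\tan}=[\mathcal S(P_k)\nu(x_0)]_{\tan}=0$. The remaining radii are covered by the energy bound. ∎

### 5.2. Proof of Theorem 1.9

**The domain.** Take a smooth bounded domain $\Omega_0$ with $\Omega_0\cap B_2=B_2\cap\{x_n>0\}$, such that no nonzero rigid motion is tangent to $\partial\Omega_0\setminus B_1$. Put $x_k=2^{-k}e_1$ and $R_k=2^{-k-2}$ for $k\ge1$. Fix a nonzero $\chi\ge0$, smooth and compactly supported in the unit ball of $\mathbb R^{n-1}$. Replace the flat part of the boundary by the graph of

$$h=\sum_k\delta_kr_k^2\,\chi\Big(\frac{x'-x_k'}{r_k}\Big),\qquad\delta_k=L_k\sigma(r_k).$$

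We will choose $L_k$ large, and then $r_k\ll R_k$ so small that $\delta_kr_k\le2^{-k}$. By hypothesis we can also arrange $\delta_k\le\varsigma(r_k)$.

The gradient of the $k$-th term has second differences at most $c\delta_k\min\{|y'|^2/r_k,r_k\}\le c|y'|\varsigma(|y'|)$. A second difference involves at most three terms, so $\partial\Omega\in Z^\varsigma$. If $\sigma(r)\to0$ we arrange $\delta_k\to0$, and then $h\in C^2$. Korn's inequality for tangent fields holds uniformly on all these domains.

It suffices to show that, for suitable $L_k$ and $r_k$, (1.7) fails with $C=k$, whatever the other bumps are. Move the origin to $x_k$ and drop the index. Constants may now depend on $k$, but not on $L$ or $r$. Choose $m$ and $b$ realizing the infimum in (1.5) up to a factor $2$. Rescale as in Subsection 5.1, so that $m=1=\Phi'(1)$.

**A flow over the flat boundary.** Put $\vartheta=b/W(r)\le1$ and $f(t)=\vartheta W(\max\{t,8r\})$. Let $g$ be a mollification of $\Psi\circ f$ in the variable $\log t$, at scale $\log2$. Then $g$ is constant on $[0,4r]$ and $g\sim\Psi\circ f$. With $\kappa_t=\vartheta\omega(t)\Psi(f(t))/f(t)\le\Psi(f(t))$ we have

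$$|t^jg^{(j)}(t)|\le c\kappa_t\quad(j=1,2,3),\qquad\Phi'_{g(t)}(\kappa_t)\le c\,\omega(t).$$

Let $\xi$ be a radial cutoff between $B_{R/4}$ and $B_{R/2}$. With $\nabla^\perp=(\partial_n,0,\dots,0,-\partial_1)$ put

$$u_0=\nabla^\perp\big[\xi(x)\,(1+g(|x|)x_1)\,x_n\big],\qquad F_0=\mathcal S(Du_0).$$

Write $P_*=e_1\otimes e_1-e_n\otimes e_n$ and $P=g(0)P_*$. Then $u_0=e_1+Px$ on $B_{4r}$. Since $|\mathcal S(P)|+\omega(r)\sim b$, (2.2) gives

$$\kappa(P,\omega(r))\le c\sigma(r)=c\delta/L.\tag{5.4}$$

For $|x|=t\le R/4$ we have $|Du_0-g(t)P_*|+t|\nabla Du_0|\le c\kappa_t$. For $|x|\ge R/8$, $Du_0$ is bounded in $C^1$. So (2.1) and Lemma 2.1 give

$$|F_0(x)-F_0(y)|\le c\,\omega(|x|)\big(|x-y|/|x|\big)^\gamma\qquad\text{if }|x-y|\le|x|/2.$$

This bounds the oscillation on $B_\varrho(x)$ by $c\,\omega(\varrho)$ when $\varrho\le|x|/2$. On $B_\varrho(0)$, chaining gives $|F_0(y)-F_0(\varrho e_1)|\le c\,\omega(\varrho)\log(2\varrho/|y|)$. Hence $\|F_0\|_{\mathrm{BMO}_\omega(\mathbb R^n)}\le c$. The entries $(F_0)_{in}$ with $i<n$ are odd in $x_n$, so $F_0$ is also bounded in $\overline{\mathrm{BMO}}_\omega$ of the half space.

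**Adaptation to the bump.** Let $\xi_r$ be a cutoff between $B_{2r}$ and $B_{3r}$. Let $O(x')$ be a rotation taking $-e_n$ to $\nu(x',h(x'))$, depending smoothly on $\nabla h$ and equal to $I$ where $\nabla h=0$. Put

$$F=F_0+\xi_r\big(O\mathcal S(P)O^\top-\mathcal S(P)\big),\qquad u_1=u_0-\nabla^\perp\big[\xi_r\,(1+g(0)x_1)\,h\big].$$

For small $r$,

$$|F-F_0|+r|\nabla(F-F_0)|\le cW(r)\delta r\le\omega(r).$$

On the bump we have $[F\nu]_{\tan}=0$ and $|\nu+e_n|\le c\delta r$. It follows that $\|F\|_{\overline{\mathrm{BMO}}_\omega}\le c$. Indeed, at points of the bump one uses the Lipschitz bound for radii below $r$. For larger radii one uses the half space estimate and $|F|\le cW(r)$.

The field $u_1$ is solenoidal. It is tangent to $\partial\Omega$, since its stream function vanishes there. Both $Du_1-Du_0$ and $F-\mathcal S(Du_1)$ are supported in $U=\Omega\cap B_{3r}$, where they are bounded by $c\delta$ and $c\Phi'_{|P|}(\delta)$ respectively. Let $u$ be the solution with datum $F$. Testing with $u-u_1$ and using Young's inequality gives

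$$\int_\Omega|V(Du)-V(Du_1)|^2\le cr^n\Phi_{|P|}(\delta).\tag{5.5}$$

In particular, $P'=\langle Du\rangle_U$ satisfies $|P'-P|\le c\delta$.

**The contradiction.** Suppose that (1.7) holds with $C=k$. Then $Du$ and $Du_1$ are bounded in $L^{4n}(\Omega)$ as $r\to0$ with $L$ fixed. The right side of (5.5) tends to $0$, so $D(u-u_1)\to0$ in $L^{2n}$. By the Korn and Sobolev inequalities, $\sup_U|u-e_1|\to0$.

Since $Du-P'$ has mean zero on $U$,

$$\langle|V(Du)-V(P')|^2\rangle_U\le c\big\langle(\mathcal S(Du)-\langle\mathcal S(Du)\rangle_U):(Du-P')\big\rangle_U .$$

By (1.7) and the Young and John–Nirenberg inequalities, $(P',c\,\omega(r))$ controls $Du$ on $U$. By (5.4),

$$\Phi'_{|P'|}(\delta)\sim\Phi'_{|P|}(\delta)\ge c^{-1}L^{p_1-1}\omega(r).$$

Hence $\kappa(P',c\,\omega(r))\le cL^{-e}\delta$ with $e=(p_1-1)/(p_2-1)$.

The Korn, Poincaré and trace inequalities now give an affine field $\ell$ with $D\ell=P'$ such that the mean of $|u-\ell|$ over the graph above $\{|x'|<2r\}$ is at most $cL^{-e}\delta r$. On this graph, as $r\to0$,

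$$u_n=\nabla h\cdot u'=\partial_1h+o(\delta r),\qquad\ell_n(x',h(x'))=\ell_n(x',0)+o(\delta r).$$

After rescaling, $\partial_1\chi$ is therefore within $cL^{-e}+o(1)$ of an affine function in $L^1(\{|x'|<2\})$. This is false if $L$ is large and $r$ is small. ∎

## 6. A singular solution: proof of Theorem 1.3

Auxiliary letters are reassigned in this section. We work first in $\mathbb R^4$, with

$$x=(x',z)\in\mathbb R^3\times\mathbb R,\qquad\rho=|x'|,\qquad s=z/\rho=\cot\theta .$$

We construct a velocity $u$ and a viscosity $\mu(s)$ such that $|Du|$ and $\mu|Du|$ both decrease strictly for $s>0$. The relation between these two functions will define $\Phi'$.

### 6.1. Reduction to an ordinary differential equation

Given a smooth odd function $q(s)$, put

$$j=sq'-2q,\qquad E'=j,\qquad P=-\int_0^stj(t)\,dt,\qquad h=\tfrac13(sq-E),$$

where the additive constant in $E$ is free. Then $h'=q$. Define

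$$u(x)=\big(h(s)\,x',\ zE(s)+\rho P(s)\big).$$

This field is one-homogeneous, $O(3)$-equivariant, and symmetric under reflection in $\{z=0\}$. In the cylindrical frame, $Du$ has diagonal entries $h-sq,\ h,\ h,\ E$ and $\rho z$-entry $\frac12(P+q)$. Thus $\operatorname{div}u=0$, and $N=|Du|$ satisfies

$$N^2=\tfrac43E^2+\tfrac23s^2q^2+\tfrac12(P+q)^2 .$$

Let $Y=x\cdot u=\rho^2w(s)$. Here $w=h+s^2E+sP$ and $w'=q+P+2sE$. We compute

$$B:=\nabla s\cdot\nabla Y=(1+s^2)w'-2sw=\tfrac83sE+(1-s^2)P+\big(1+\tfrac13s^2\big)q,$$

$$L:=\Delta Y=(1+s^2)w''-4sw'+6w=\frac{(1+s^2)^2j+2q}s+2sP,$$

$$(N^2)'=\frac{jB}s+4sq^2+\frac{2q(P+q)}s.\tag{6.1}$$

**Lemma 6.1.** *Let $u$ and $\mu=\mu(s)$ be smooth on $\mathbb R^4\setminus\{0\}$, and suppose that*

$$B\mu'+L\mu=1.\tag{6.2}$$

*Then $\operatorname{div}(\mu Du)=\nabla\pi$ weakly in $\mathbb R^4$, where $\pi-\frac12\log|x|$ is zero-homogeneous and smooth away from the origin.*

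*Proof.* Euler's identity gives $\nabla Y=2(Du)x$. Since $\operatorname{tr}Du=0$, the field $f=2\operatorname{div}(\mu Du)$ satisfies $x\cdot f=\operatorname{div}(\mu\nabla Y)=1$. By homogeneity and symmetry, $f=|x|^{-1}(e_r+f_1(\theta)e_\theta)$. This is the gradient of $\log|x|+\int_0^\theta f_1$. Both $\mu Du$ and $\pi$ lie in $W^{1,1}_{\rm loc}(\mathbb R^4)$, so the equation holds across the origin. ∎

Equation (6.2) implies

$$B\mu''+(B'+L)\mu'=-L'\mu.\tag{6.3}$$

In terms of $\Sigma=\mu N$ it reads

$$\frac BN\,\Sigma'+H\Sigma=1,\qquad H=\frac{L-BN'/N}N.\tag{6.4}$$

We use two elementary facts about linear equations.

**(O1)** If $\alpha,f$ are smooth and even and $\alpha(0)>0$, then $sy'+\alpha y=f$ has exactly one solution bounded near $0$, namely

$$y(s)=\int_0^1f(ts)\exp\Big(-\int_{ts}^s\alpha(r)\frac{dr}r\Big)\frac{dt}t .$$

It is smooth and even, it is positive if $f$ is, and it depends continuously on $\alpha,f$ in $C^\infty$.

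**(O2)** Let $B(s_*)=0$ and $B'(s_*)<0<\alpha(s_*)$, with $\alpha,f$ continuous. Then every solution of $By'+\alpha y=f$, on either side of $s_*$, tends to $f(s_*)/\alpha(s_*)$ at $s_*$. To see this, use the variable $\int ds/B$, which tends to $+\infty$ from both sides.

### 6.2. A profile

For a function $q_1$ write

$$J=2q_1-sq_1',\qquad P_1=\int_0^stJ\,dt,\qquad\Lambda=q_1'+\big(\tfrac23s-s^3\big)J+2sP_1 .$$

**Lemma 6.2.** *There is a smooth odd $q_1$, vanishing for $s\ge3$, such that $J'(0)=\Lambda(0)>0$, $J>0$ on $(0,3)$, and*

$$0\le q_1\le cJ,\qquad\Lambda(s)-\Lambda(0)\ge c^{-1}s^2\qquad\text{on }[0,3].$$

*Proof.* Let $J_*$ be smooth and nonincreasing, equal to $1$ on $[0,2]$, positive on $[0,3)$ and zero on $[3,\infty)$. Put $q_*=s^2\int_s^\infty J_*t^{-3}dt$, so that $2q_*-sq_*'=J_*$ and $0\le q_*\le J_*/2$. Let $P_*$ and $\Lambda_*$ be the associated functions.

On $[0,2]$ we have $q_*=\frac12-ds^2$ with $0<d<\frac18$, and $\Lambda_*=(\frac23-2d)s$. Moreover,

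$$(\Lambda_*/s)'=-\big(s^{-2}-\tfrac23+s^2\big)J_*'\ge0 .$$

Hence $\Lambda_*\ge\frac5{12}s$ for all $s\ge0$.

We modify $q_*$ near $0$ to make it odd. Let $\vartheta$ be smooth, odd and concave on $[0,\infty)$, with $\vartheta(v)=v$ on $[0,\frac12]$ and $\vartheta=1$ on $[2,\infty)$. For small $\delta>0$ put

$$\chi(t)=\vartheta\big(t\sqrt{t^2+\delta^6}\big),\qquad q_1(s)=\chi(s/\delta)\,q_*(|s|).$$

Then $0\le t\chi'<2\chi$ for $t>0$, and $\chi=1$ for $t\ge2$. Also $J'(0)=\Lambda(0)=q_1'(0)=\delta^2/2$.

For $0<t=s/\delta\le2$ we have $J=\chi-t\chi'q_*\in(0,1]$. This proves the claims about $J$ and $q_1$. In the same range,

$$\Lambda=\frac{\chi'q_*}\delta\Big(1-\tfrac23s^2+s^4\Big)+s\chi\Big(\tfrac23-2d-s^2\Big)+2sP_1\ \ge\ \frac{1-s^2}{2\delta}\chi'+\frac{s\chi}3 .$$

We distinguish three ranges.

- If $t\le\frac12$, then $\chi'\ge\sqrt{t^2+\delta^6}\ge\delta^3+t^2/3$. Hence $\Lambda\ge\delta^2/2+t^2/(12\delta)$.
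- If $\frac12\le t\le2$, then $\chi\ge\frac14$. Hence $\Lambda\ge\delta/24$.
- If $s\ge2\delta$, then $\Lambda=\Lambda_*-2s(P_*-P_1)\ge(\frac5{12}-4\delta^2)s$.

Any sufficiently small $\delta$ gives the result. ∎

### 6.3. A solution with a conical singularity on the axis

Take $q=\varepsilon q_1$, with $E=1$ for $s\ge3$. We mark the resulting functions by the index $0$. As $\varepsilon\to0$, on $[0,3]$,

$$B_0=s\big(\tfrac83+O(\varepsilon)\big),\qquad(N_0^2)'=-\varepsilon J\big(\tfrac83+O(\varepsilon)\big),\qquad H_0=\tfrac{\sqrt3}2\,\varepsilon\Lambda+O(\varepsilon^2).\tag{6.5}$$

The second formula uses $q_1\le cJ$. The third holds in $C^2$, with an even remainder; it uses $B_0N_0'/N_0=-\frac83\varepsilon sJ+O(\varepsilon^2)$. Consequently $H_0\sim\varepsilon$ and $H_0-H_0(0)\sim\varepsilon s^2$.

Let $\Sigma_0=\mu_0N_0$ be the solution of (6.4) given by (O1). The function $\xi=1-H_0(0)\Sigma_0$ satisfies

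$$\frac{B_0}{N_0}\,\xi'+H_0\xi=H_0-H_0(0).$$

By (O1), $0\le\xi\le c\varepsilon s^2$. The equation then gives $\xi'\ge c^{-1}\varepsilon s$ for small $\varepsilon$. We fix such an $\varepsilon$, with $a:=\varepsilon P_1(3)<\frac12$.

For $s\ge3$ we have $P_0=a$, the function $N_0$ is constant, and

$$B_0=a+s\big(\tfrac83-as\big),\qquad L_0=2as,\qquad B_0'+L_0=\tfrac83 .$$

The function $B_0$ has exactly one positive zero $s_0$. It is simple, and $s_0>8/(3a)>3$. We know that $\mu_0'(3)<0$. By (6.3), $\mu_0'$ cannot have a first zero in $(3,s_0)$, since $\mu_0''$ would be negative there. Therefore

$$\Sigma_0'(s)/s<0\quad\text{on }[0,s_0),\qquad N_0'(s)/s<0\quad\text{on }[0,3).\tag{6.6}$$

Two defects remain. The function $N_0$ is constant for $s\ge3$, and there $u_z=z+a\rho$ is not smooth on the axis. One perturbation removes both.

### 6.4. Rounding the cone

Fix $s_1\in(8/(3a),s_0)$, let $\tau>0$ be small, and put $R=\sqrt{1+\tau^2s^2}$. For $s\ge s_1$ we prescribe $u_z=z+a\sqrt{\rho^2+\tau^2z^2}$. More precisely, we take

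$$E=1+\frac{a\tau^2s}R,\qquad P=\frac aR,\qquad j=\frac{a\tau^2}{R^3},\qquad q=q^\tau:=-s^2\int_s^\infty j(t)\,\frac{dt}{t^3}.\tag{6.7}$$

Then $h(s)=-\int_0^1t^2E(s/t)\,dt$ is a smooth function of $s^{-2}$. So $u$ is smooth near the positive $z$-axis.

The functions in (6.7) satisfy

$$|q|\le\tfrac12j,\qquad sj\le a\tau,\qquad|j'|\le j\min\{3/s,\tfrac32\tau\},$$

$$0\le sq'=j+2q=-s^2\int_s^\infty j'(t)\frac{dt}{t^2}\le j\min\{1,\tfrac32\tau s\}.$$

Inserting these bounds gives, uniformly on $[s_1,\infty)$,

$$\frac{(N^2)'}j=\frac83-\frac{as}R+O(\tau),\qquad\frac Bs=\frac83-(1-s^{-2})\frac{as}R+O(\tau).\tag{6.8}$$

Furthermore $L=a\tau^2s^3R^{-3}+2as/R+(2s+s^{-1})j+2q/s$, so that

$$L'=aR^{-3}\big(2+3\tau^2s^2R^{-2}+O(\tau^2)\big).$$

The function $s/R$ increases, and $as_1>8/3$. Hence, for small $\tau$,

$$(N^2)'\le-c^{-1}j,\qquad L'\ge aR^{-3}\qquad\text{on }[s_1,\infty).\tag{6.9}$$

In particular, $N$ and $L$ have nondegenerate extrema on the axis as functions of $1/s$.

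**Gluing.** Choose a smooth nondecreasing $\Gamma$ with $\Gamma=0$ on $[0,2]$, $\Gamma(3)>0$ and $\Gamma=1$ on $[s_1,\infty)$, such that

$$B_0\Gamma'>6\Gamma\quad\text{on }[3,8/(3a)].$$

This is possible because $B_0>0$ on that interval. Let $0\le\varphi\in C_c^\infty(1,2)$ be nonzero. For $s\ge0$ set

$$q=\varepsilon q_1+\Gamma q^\tau+c_\tau\varphi,$$

and extend $q$ oddly. We have $P(s)=-s^2q(s)+4\int_0^stq\,dt$. So there is $c_\tau=O(\tau^2)$ for which $P(s_1)$ agrees with (6.7). Choose the constant in $E$ so that $E(s_1)$ agrees as well. Then (6.7) holds for all $s\ge s_1$, and $u$ is smooth on $\mathbb R^4\setminus\{0\}$.

On $[0,s_1]$ the functions $q,E,P$ differ from those of Subsection 6.3 by $O(\tau^2)$ in every $C^k$. Moreover, $\tau^{-2}q^\tau\to-a/2$ smoothly on $[2,s_1]$. In (6.1), the terms containing $J$ or $q_1$ have a nonpositive sum, as in (6.5). On $[2,s_1]$ we therefore obtain

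$$(N^2)'\le\tau^2\big(\mathcal D+o(1)\big),\qquad\mathcal D=-\frac a2B_0\Gamma'+a\Gamma\,\frac{B_0-P_0}s .$$

For $s\ge3$ we have $(B_0-P_0)/s=\frac83-as$. By the choice of $\Gamma$, $\mathcal D<0$ on $[3,s_1]$, and hence on $[3-\iota,s_1]$ for some $\iota>0$. On $[0,3-\iota]$ we use (6.6). Together with (6.9), this shows that for small $\tau$,

$$N'(s)/s<0\qquad\text{on }[0,\infty).$$

**The viscosity.** By (6.8) and local $C^1$ convergence, $B$ has exactly one positive zero $s_*$, and $s_*\to s_0$ as $\tau\to0$. For small $\tau$ we have $B'<0$ and $B'+L>0$ at $s_*$, and thus also $L(s_*)>0$.

On $[0,s_*)$ let $\mu$ be the positive solution of (6.2) given by (O1). By (6.6) and continuous dependence, $\Sigma'/s<0$ on $[0,s_1]$ and $\mu'(s_1)<0$, provided $\tau$ is small. We now fix $\tau$. By (6.3) and (6.9), $\mu'<0$ on $[s_1,s_*)$.

On $(s_*,\infty)$ use the variable $t=1/s$. Equation (6.2) becomes

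$$t\,b\,\mu_t+L\mu=1,\qquad b=-B/s>0 .$$

The coefficients are smooth and even in $t$, and $L=3a/\tau$ at $t=0$. Let $\mu>0$ be the solution given by (O1). At $t=0$ we have $(2b+L)\mu_{tt}=-L_{tt}\mu>0$, by (6.9). Hence $\mu'<0$ for large $s$. At a largest zero of $\mu'$ in $(s_*,\infty)$, (6.3) would give $\mu''>0$, which is impossible. So $\mu'<0$ on this whole interval.

Finally, apply (O2) first to (6.2) and then to (6.3). The two pieces join to a $C^1$ function, with

$$\mu(s_*)=\frac1{L(s_*)}>0,\qquad\mu'(s_*)=-\frac{L'\mu}{B'+L}(s_*)<0 .$$

In terms of the polar angle, we have proved the following.

> **(M)** The functions $N$ and $\Sigma=\mu N$ are positive and $C^1$ on $[0,\pi/2]$, with positive derivatives in the open interval. At each endpoint they are smooth and even, with nonzero second derivatives.

### 6.5. Smoothing the viscosity

So far $\mu$ is smooth except possibly at $\theta_*=\operatorname{arccot}s_*$. Write $Y=|x|^2y(\theta)$. Equation (6.2) and incompressibility give

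$$\mathcal L_\mu y:=\frac{(\mu\sin^2\theta\;y_\theta)_\theta}{\sin^2\theta}+8\mu y=1,\qquad\int_0^{\pi/2}y\sin^2\theta\,d\theta=0,$$

$$u=|x|\,(y\,e_r+U e_\theta),\qquad U=-\frac4{\sin^2\theta}\int_0^\theta y(t)\sin^2t\,dt.\tag{6.10}$$

Let $\tilde\mu$ be $C^1$-close to $\mu$ and equal to it near both endpoints. Let $\tilde y$ solve $\mathcal L_{\tilde\mu}\tilde y=1$ with $\tilde y=y$ near $0$. Put

$$\Xi(\tilde\mu)=\Big((\tilde y-y)(\tfrac\pi2),\ \tilde y_\theta(\tfrac\pi2),\ \int_0^{\pi/2}\tilde y\sin^2\theta\,d\theta\Big).$$

We claim that the derivative of $\Xi$ at $\mu$ maps $C_c^\infty(0,\pi/2)$ onto $\mathbb R^3$. Suppose that $(\alpha_1,\alpha_2,\alpha_3)$ is orthogonal to its range. Solve $\mathcal L_\mu\psi=\alpha_3$ on $(0,\pi/2]$, with $\mu\psi=\alpha_2$ and $\mu\psi_\theta=-\alpha_1$ at $\pi/2$. Green's formula gives

$$\int_0^{\pi/2}m\,(y_\theta\psi_\theta-8y\psi)\sin^2\theta\,d\theta=0\qquad\text{for all }m\in C_c^\infty(0,\pi/2).$$

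Hence $y_\theta\psi_\theta=8y\psi$. The function $y_\theta=-B/(1+s^2)$ vanishes in $(0,\pi/2)$ only at $\theta_*$. There $y_{\theta\theta}=B'<0$ and $8y=L-B'>0$. So every nonzero solution of this first order equation, on either side of $\theta_*$, is unbounded at $\theta_*$. Thus $\psi=0$ and all $\alpha_i$ vanish, which proves the claim.

Mollify $\mu$ near $\theta_*$. By the implicit function theorem, a small correction in three fixed smooth directions restores $\Xi=0$. This gives smooth functions $\tilde\mu\to\mu$ in $C^1$ and $\tilde y\to y$ in $C^2$.

The fields defined by (6.10) are smooth away from the origin and agree with $u$ near the axis and the equator. Their symmetric gradients converge in $C^1$ on the sphere. Hence (M) persists, and we may assume that $\mu$ is smooth.

### 6.6. Conclusion

*Proof of Theorem 1.3(a).* Define $\Phi'$ on $[N(0),N(\pi/2)]$ by

$$\Phi'(N(\theta))=\Sigma(\theta).$$

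By (M), this function is smooth and positive, with positive derivative. This includes the endpoints, because a smooth even function is a smooth function of the square of its variable. Extend $\Phi'$ smoothly to $[0,\infty)$, with positive derivative and with $\Phi'(t)=t$ for small and large $t$.

Then $\mathcal S(Du)=\mu Du$, so $u$ is a solution by Lemma 6.1. It is Lipschitz and one-homogeneous. It is not linear, because $|Du|$ is not constant. For $n>4$, add dummy variables and zero components. ∎

*Proof of Theorem 1.3(b).* Let $\chi=\chi(|x|)$ be a cutoff between $B_{1/4}$ and $B_{1/2}$ in $\mathbb R^4$. By (6.10), the field

$$\hat u=|x|\Big(\chi\,y\,e_r+\big(\chi+\tfrac14|x|\chi'\big)Ue_\theta\Big)$$

is solenoidal and equals $u$ near the origin. On $\Omega=B_2\subset\mathbb R^3\times\mathbb R^{n-3}$ put

$$v(x',x'')=|x''|^{4-n}\Big(\hat u',\ \hat u_z\frac{x''}{|x''|}\Big),\qquad\hat\pi=\chi\pi,$$

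where $\hat u$, $\chi$ and $\pi$ are evaluated at $(x',|x''|-1)$. The field $v$ is solenoidal and compactly supported. It is smooth off the set $\{x'=0,\ |x''|=1\}$. Let $d$ denote the distance to this set.

Near this set, in the frame adapted to $x''/|x''|$, we have $Dv=(Du\oplus0)+X$ with $|X|\le cd$ and $|\nabla X|\le c$. The map $\mathcal S$ is smooth and $|\nabla Du|\le c/d$. So $\mathcal S(Dv)-(\mathcal S(Du)\oplus0)$ has bounded gradient. Differentiating the frame also produces only bounded terms. Hence

$$f=\operatorname{div}\mathcal S(Dv)-\nabla\hat\pi\in L^\infty(\Omega).$$

As the divergence of a compactly supported symmetric tensor, $f$ is orthogonal to rigid motions. The linear traction problem $\operatorname{div}Dw=f$, $(Dw)\nu=0$ therefore has a solution, and $w\in W^{2,t}(\Omega)$ for every $t<\infty$ by [ADN]. Put $F=Dw$. Then $F\in C^\beta(\overline\Omega)$ for every $\beta<1$, and $(v,\hat\pi)$ solves (1.1)–(1.2).

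At a singular point, the rescalings of $\mathcal S(Dv)$ converge in $L^1_{\rm loc}$ to the nonconstant zero-homogeneous field $\mathcal S(Du)\oplus0$. Thus $\mathcal S(Dv)\notin\mathrm{VMO}$. ∎

## References

- [AACG] P. Acevedo Tapia, C. Amrouche, C. Conca, A. Ghosh, *Stokes and Navier–Stokes equations with Navier boundary conditions*, J. Differential Equations 285 (2021).
- [ADN] S. Agmon, A. Douglis, L. Nirenberg, *Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II*, Comm. Pure Appl. Math. 17 (1964).
- [BCDS] D. Breit, A. Cianchi, L. Diening, S. Schwarzacher, *Global Schauder estimates for the $p$-Laplace system*, Arch. Ration. Mech. Anal. 243 (2022).
- [BS] D. Breit, S. Schwarzacher, *The Stokes problem with Navier boundary conditions in irregular domains*, arXiv:2502.06433.
- [CGPS] A. Cianchi, F. Giannetti, A. Passarelli di Napoli, C. Scheven, *Fractional higher differentiability of solutions to strongly nonlinear Stokes systems*, arXiv:2511.22675.
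- [DE] L. Diening, F. Ettwein, *Fractional estimates for non-differentiable elliptic systems with general growth*, Forum Math. 20 (2008).
- [DKS1] L. Diening, P. Kaplický, S. Schwarzacher, *BMO estimates for the $p$-Laplacian*, Nonlinear Anal. 75 (2012).
- [DKS2] L. Diening, P. Kaplický, S. Schwarzacher, *Campanato estimates for the generalized Stokes system*, Ann. Mat. Pura Appl. 193 (2014); arXiv:1211.3893.
- [DM] E. DiBenedetto, J. Manfredi, *On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems*, Amer. J. Math. 115 (1993).
- [DRS] L. Diening, M. Růžička, K. Schumacher, *A decomposition technique for John domains*, Ann. Acad. Sci. Fenn. Math. 35 (2010).
- [DSV] L. Diening, B. Stroffolini, A. Verde, *Everywhere regularity of functionals with $\varphi$-growth*, Manuscripta Math. 129 (2009).
- [MoS] C. Mooney, O. Savin, *Some singular minimizers in low dimensions in the calculus of variations*, Arch. Ration. Mech. Anal. 221 (2016).
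- [MS] V. Mácha, S. Schwarzacher, *Global continuity and BMO estimates for non-Newtonian fluids with perfect slip boundary conditions*, Rev. Mat. Iberoam. 37 (2021); arXiv:1710.09426.
- [N] J. Nečas, *Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity*, in: Theory of Nonlinear Operators, Akademie-Verlag, Berlin, 1977.
- [SY] V. Šverák, X. Yan, *A singular minimizer of a smooth strongly convex functional in three dimensions*, Calc. Var. Partial Differential Equations 10 (2000).
- [U] K. Uhlenbeck, *Regularity for a class of non-linear elliptic systems*, Acta Math. 138 (1977).
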